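\documentclass{amsart}
\usepackage{amssymb,fullpage,hyperref}
\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\R{\mathbb R}\def\C{\mathbb C}\def\F{\mathbb F}
\def\G{\mathbf G}\def\cG{\mathcal G}\def\g{\mathfrak g}
\def\Vol{{\rm Vol}}\def\SL{{\rm SL}}\def\Ad{{\rm Ad}}\def\tors{{\rm tors}}
\def\Tor{{\rm Tor}}\def\Ext{{\rm Ext}}\def\gr{{\rm gr}\,}\def\tr{{\rm tr}}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\title{Nearly exponential torsion growth for arithmetic locally symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every isotypic semisimple Lie group without discrete series contains a sequence of co-compact congruence lattices whose integral homology, with trivial coefficients, has torsion of size $\exp(\Vol^{1-o(1)})$. For groups of fundamental rank one this is the growth predicted by Bergeron and Venkatesh, up to the $o(1)$ in the exponent. The result follows from a lower bound inside a single commensurability class, with an exponent that tends to $1$ with the degree of the field of definition. The method also applies to $\SL(3,\Z)$, where it gives congruence subgroups $\Gamma$ with $\log|H_2(\Gamma,\Z)_\tors|\gg[\SL(3,\Z):\Gamma]^{7/8}$.
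\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $k$ be a number field of degree $d$ and let $\G$ be a simply connected, absolutely almost simple group over $k$. Put $G_\infty=\G(k\otimes\R)$, let $K_\infty$ be a maximal compact subgroup and let $X=G_\infty/K_\infty$. We are interested in the torsion in $H_*(\Gamma\backslash X,\Z)$ for congruence subgroups $\Gamma\subset\G(k)$. For torsion-free $\Gamma$ its logarithm is $O_X(\Vol(\Gamma\backslash X))$, uniformly in $k$. Fr\k{a}czyk \cite{Fr} proved this for $X=\mathbb H^3$ as a consequence of his strong limit multiplicity theorem, and Fr\k{a}czyk, Hurtado and Raimbault \cite{FHR1} proved it in general. How large the torsion really is should depend on the \textbf{fundamental rank}
$$\delta:={\rm rank}_\C\,G_\infty-{\rm rank}_\C\,K_\infty,$$
which vanishes exactly when $G_\infty$ has discrete series. Bergeron and Venkatesh \cite{BV} conjecture that along a tower of co-compact congruence subgroups with trivial intersection, the logarithm of the torsion is linear in the volume if $\delta=1$ and sublinear otherwise. For trivial coefficients the lower bound in this conjecture is open.

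We prove a lower bound that comes arbitrarily close to linear when $X$ is fixed and $d$ is large. Write
$$N:=\dim X,\qquad D:=\dim G_\infty=d\dim\G,\qquad r:=h^\vee-1,$$
where $h^\vee$ is the dual Coxeter number of $\G$. In particular $r\geq1$. Call an odd prime $p$ \textbf{split} if it splits completely in $k$ and $\G$ is split at all places above $p$. There are infinitely many split primes. Put
$$t_p(\Gamma):=\sum_i\dim_{\F_p}\big(H_i(\Gamma,\Z)_\tors\otimes\F_p\big),\qquad\textrm{so that}\qquad |H_*(\Gamma,\Z)_\tors|\geq p^{t_p(\Gamma)}.$$
By a \textbf{congruence tower} in $\Gamma$ we mean a decreasing sequence of torsion-free congruence subgroups of $\Gamma$ with trivial intersection. The main estimate is the following.

\begin{theorem}\label{thm:main}
Assume that $\delta>0$ and $dr>N-2$. Let $\Gamma\subset\G(k)$ be a congruence subgroup. For every sufficiently large split prime $p$ there is a congruence tower $(\Gamma_j)$ in $\Gamma$ such that
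$$t_p(\Gamma_j)\gg\Vol(\Gamma_j\backslash X)^{1-\frac{N-2}{D}}.$$
\end{theorem}

We now describe what this estimate and its proof give for particular groups.

\subsection{Groups without discrete series}
A semisimple Lie group is \textbf{isotypic} if the simple factors of its complexified Lie algebra are all isomorphic. Every simple group is isotypic, and so is every semisimple group without compact factors that has an irreducible lattice.

\begin{theorem}\label{thm:all}
Let $G$ be a connected isotypic semisimple Lie group with finite center, without compact factors and without discrete series. Let $X$ be its symmetric space. For every sufficiently large prime $p$ there are closed congruence arithmetic manifolds $M_j=\Gamma_j\backslash X$, with injectivity radius tending to infinity, such that
$$t_p(\Gamma_j)\geq\Vol(M_j)^{1-o(1)}.$$
\end{theorem}

Together with the upper bound of \cite{Fr,FHR1} this gives:

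\begin{corollary}\label{cor:all}
The manifolds of Theorem \ref{thm:all} satisfy
$$\lim_{j\to\infty}\frac{\log\log|H_*(M_j,\Z)_\tors|}{\log\Vol(M_j)}=1.$$
\end{corollary}

So the exponent $1$ in that upper bound is optimal for every such $X$, already among congruence manifolds. For $\delta=1$ it is the exponent predicted in \cite{BV}. For $\delta\geq2$, where the $L^2$-torsion vanishes and sublinear growth is expected, the corollary shows that no power saving can hold uniformly over congruence lattices.

\subsection{Hyperbolic manifolds}
\begin{theorem}\label{thm:hyp}
Let $N\geq3$ be odd and let $M$ be a congruence arithmetic hyperbolic $N$-manifold defined over a field of degree $d\geq2$. There is a congruence tower of covers $M_j\to M$ with
$$\log|H_*(M_j,\Z)_\tors|\gg\Vol(M_j)^{1-\frac{2(N-2)}{dN(N+1)}}.$$
\end{theorem}

For $N=3$ the field is the invariant trace field, the condition $d\geq2$ is automatic, the torsion lies in $H_1$ and the exponent is $1-\frac1{3d}$. Bianchi manifolds are included, with exponent $5/6$.

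\subsection{The group $\SL(3,\Z)$}
Here $dr=2$ and $N-2=3$, so Theorem \ref{thm:main} does not apply. However, $N-2$ enters only as an upper bound for the codimension of completed homology, and for $\SL(3,\Z)$ this codimension is at most $1$.

\begin{theorem}\label{thm:sl3}
For every sufficiently large prime $p$ there is a congruence tower $(\Gamma_j)$ in $\SL(3,\Z)$, of $p$-power levels, such that
$$\dim_{\F_p}\big(H_2(\Gamma_j,\Z)_\tors\otimes\F_p\big)\gg[\SL(3,\Z):\Gamma_j]^{7/8}.$$
\end{theorem}

\subsection{Comparison with previous work}
Exponential growth of torsion is known for strongly acyclic coefficients \cite{BV}; see also \cite{MM,MR}. The proofs use analytic torsion. Trivial coefficients are never strongly acyclic, and small eigenvalues and regulators then obstruct the method. For $3$-manifolds Bergeron, \c{S}eng\"un and Venkatesh \cite{BSV} obtain the predicted growth conditionally, and L\^e \cite{Le} proved the predicted upper bound. Large injectivity radius does not by itself force torsion, since Guo \cite{Guo} has constructed cofinal towers of hyperbolic link complements with none.

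Our results fall short of the conjecture of \cite{BV}. The exponents are smaller than $1$, they are attained along some towers rather than all, and in general we do not determine the degree in which the torsion occurs.

The closest earlier result is due to Calegari and Emerton \cite{CE1}. They show that in a $p$-adic analytic tower of $3$-manifolds whose group has dimension $D>3$, the mod $p$ homology grows at least like $\Vol^{1-1/D}$. Section \ref{sec:modp} is their argument (see also \cite{CE2}) carried out in any dimension. A bound of this kind does not yet give torsion, because the classes might all lift to characteristic zero. The general upper bound for rational Betti numbers in such towers is $O(\Vol^{1-1/D})$ \cite{BLLS}, which is too weak to exclude this.

The new ingredient is a way to exclude it, valid for all $\G$. If there is little torsion, then the character of $\G(k\otimes\Q_p)$ on rational cohomology is almost a \emph{positive} measure near the identity. This measure is invariant under conjugation, and it has no atom at the identity because $\delta>0$. Such a measure gives very little mass to small congruence subgroups. Hence the rational Betti numbers are too small to account for the mod $p$ homology.

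The positivity comes from the well-known monotonicity of normalized mod $p$ Betti numbers in $p$-covers (see \cite{BLLS}). Conjugation by the non-compact $p$-adic group was used by Marshall \cite{Ma} to bound the cohomology of ${\rm GL}_2$ from above. Our averaging inequality is in the spirit of the Margulis function technique of \cite{EM}. A different link between torsion and the representation on rational homology, through regulator constants, was found by Bartel and Page \cite{BP}.

\subsection{Outline of the paper}
Section \ref{sec:back} fixes the congruence subgroups and recalls the facts we need about Iwasawa algebras. In Section \ref{sec:modp} we bound mod $p$ homology from below. Positivity of the character is proved in Section \ref{sec:pos}. In Section \ref{sec:local} we use it to bound rational Betti numbers in terms of torsion, one place at a time. Section \ref{sec:proof} combines the places and proves Theorem \ref{thm:main} in a more precise form. Theorems \ref{thm:all}, \ref{thm:hyp} and \ref{thm:sl3} are deduced in Section \ref{sec:app}.

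\subsection{Notation}
\begin{itemize}
\item We assume throughout that $\delta>0$. Then $G_\infty$ is non-compact and $3\leq N<D$.
\item Congruence subgroups are taken in the simply connected group $\G$.
\item $\cG$ is the simply connected Chevalley group scheme over $\Z$ of the same type as $\G$. Its Lie algebra is $\g$, and $e:=\dim\G$, so that $D=de$.
\item $b(\Gamma):=\sum_i\dim H_i(\Gamma,\Q)$ is the total Betti number.
\item $x^+:=\max(x,0)$.
\item Implied constants may depend on $\G$, on $p$ and on the level away from $p$, unless stated otherwise.
\end{itemize}

\section{Background}\label{sec:back}

\subsection{Congruence subgroups}\label{sec:cong}
Fix a split prime $p$ and an identification $\G(k\otimes\Q_p)=\cG(\Q_p)^d$. Fix also a compact open subgroup $V$ of the finite adelic points of $\G$ away from $p$. Put $K:=\cG(\Z_p)$, and for $m\geq1$ put
$$K_m:=\ker\big(K\to\cG(\Z/p^m)\big)=\exp\big(p^m\g(\Z_p)\big),\qquad U_m:=K_m^d.$$
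We have $[K_1:K_m]=p^{e(m-1)}$. The group $U_1$ is a uniform pro-$p$ group of dimension $D$, and $U_m$ is the set of its $p^{m-1}$-th powers.

For an open subgroup $H\subset U_1$ let
$$\Gamma_H:=\G(k)\cap(V\times H).$$
This is a congruence subgroup, and it is torsion-free because $K_1$ is. The manifold $\Gamma_H\backslash X$ is orientable, since $G_\infty$ is connected. It has the homotopy type of a finite complex \cite{BS}.

Let $\mu$ be the Haar measure on $\cG(\Q_p)^d$ with $\mu(U_1)=1$. By strong approximation \cite[Theorem 7.12]{PR} the group $\Gamma_{U_1}$ is dense in $U_1$, so $[\Gamma_{U_1}:\Gamma_H]=\mu(H)^{-1}$.

\subsection{Normalized homology}
Define
$$\beta(H):=\mu(H)\,b(\Gamma_H),\qquad\tau(H):=\mu(H)\,t_p(\Gamma_H).$$
The universal coefficient theorem gives
\begin{equation}\label{eq:uct}
\dim H_*(\Gamma_H,\F_p)=b(\Gamma_H)+2t_p(\Gamma_H).
\end{equation}

\begin{lemma}\label{lem:luck}
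For every open subgroup $W\subset K_1^{d-1}$ we have $\lim_{m\to\infty}\beta(K_m\times W)=0$.
\end{lemma}
\begin{proof}
The groups $\Gamma_{K_m\times W}$ are normal in $\Gamma_{K_1\times W}$. They intersect trivially because $\G(k)$ embeds in each factor $\cG(\Q_p)$. By L\"uck's approximation theorem \cite{Lu}, the limit is proportional to the sum of the $L^2$-Betti numbers of $\Gamma_{K_1\times W}$. These vanish when $\delta>0$. For co-compact lattices this is \cite[Theorem 1.1]{Ol}, and it extends to all lattices by proportionality \cite{Ga}.
\end{proof}

\subsection{Iwasawa algebras}
Let $\Lambda:=\F_p[[U_1]]$ and let $J$ be its augmentation ideal. The ring $\Lambda$ is Noetherian. Its graded ring for the $J$-adic filtration is $P=\F_p[x_1,\ldots,x_D]$, where $x_i$ is the symbol of $g_i-1$ for a minimal generating set $g_1,\ldots,g_D$ of $U_1$ \cite[Chapter 7]{DDMS}.

The \textbf{grade} of a finitely generated $\Lambda$-module $E$ is $j(E):=\min\{a\mid\Ext^a_\Lambda(E,\Lambda)\neq0\}$, with $j(0)=\infty$. The ring $\Lambda$ is Auslander regular, and the following facts are standard \cite[\S5]{AB}.
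\begin{enumerate}
\item[(G1)] If $E\neq0$, then the Krull dimension of $\gr E$ is $D-j(E)$.
\item[(G2)] If $0\to E'\to E\to E''\to0$ is exact, then $j(E)=\min(j(E'),j(E''))$.
\item[(G3)] We have $j(\Ext^a_\Lambda(E,\Lambda))\geq a$, with equality for $a=j(E)$.
\end{enumerate}

\section{Lower bound on mod $p$ homology}\label{sec:modp}

\subsection{Codimension of completed homology}
Let $M:=\Gamma_{U_1}\backslash X$. Let $C_\bullet$ be the chain complex, with coefficients in $\Lambda$, of a finite complex homotopy equivalent to $M$. It is a bounded complex of finitely generated free $\Lambda$-modules. With $R_n:=\F_p[U_1/U_n]$ we have
$$H_*(R_n\otimes_\Lambda C_\bullet)=H_*(\Gamma_{U_n},\F_p),\qquad E_i:=H_i(C_\bullet)=\varprojlim_nH_i(\Gamma_{U_n},\F_p).$$
The \textbf{codimension of completed homology} is
$$c_p:=\min_i j(E_i).$$
Note that $E_0=\F_p$ has grade $D$.

\begin{lemma}\label{lem:codim}
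If $j(E_i)=c_p$, then $c_p+i$ is at most the cohomological dimension of $\Gamma_{U_1}$. Moreover $c_p\leq N-2$.
\end{lemma}
\begin{proof}
Write $c=c_p$ and consider the spectral sequence
$$\Ext^a_\Lambda(E_l,\Lambda)\Rightarrow H^{a+l}({\rm Hom}_\Lambda(C_\bullet,\Lambda))=H^{a+l}(M,\Lambda).$$
The terms with $a<c$ vanish. By (G3), the terms with $a>c$ have grade greater than $c$, and $\Ext^c_\Lambda(E_i,\Lambda)$ has grade $c$. This term receives no non-zero differential, and the differentials leaving it land in modules of grade greater than $c$. By (G2), what survives of it has grade $c$. Hence
$$j(H^{c+i}(M,\Lambda))\leq c.$$
In particular $H^{c+i}(M,\Lambda)\neq0$, which is the first assertion.

It follows that $c\leq N<D$, so $i\geq1$. If $M$ is not compact, then its cohomological dimension is at most $N-1$, and so $c\leq N-2$. If $M$ is compact, then Poincar\'e duality identifies $H^{c+i}(M,\Lambda)$ with $E_{N-c-i}$, once left and right modules are exchanged by $g\mapsto g^{-1}$. This module has grade less than $D$, so $N-c-i\geq1$. Again $c\leq N-2$.
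\end{proof}

\subsection{Passing to finite level}
For $a=0$ the next lemma is in Emerton--Pa\v{s}k\=unas \cite[\S2]{EP}. The higher $\Tor$ groups are handled by the usual argument from Hilbert--Kunz theory.

\begin{lemma}\label{lem:tor}
Let $E\neq0$ be a finitely generated $\Lambda$-module and let $f=D-j(E)$. Then
$$\dim(R_n\otimes_\Lambda E)\gg_E p^{fn},\qquad\dim\Tor_a^\Lambda(R_n,E)\ll_E p^{fn}\quad\textrm{for all }a.$$
\end{lemma}
\begin{proof}
Put $q=p^{n-1}$. The kernel of $\Lambda\to R_n$ is generated by the elements $g^q-1=(g-1)^q\in J^q$. So $R_n\otimes_\Lambda E$ surjects onto $E/J^qE$, whose dimension is $\gg q^f$ by (G1).

For the upper bound, note that $x_i^q$ vanishes in $\gr R_n$. Comparing dimensions gives $\gr R_n=P/(x_1^q,\ldots,x_D^q)$. A graded free resolution of $\gr E$ lifts to a filtered free resolution of $E$, so
$$\dim\Tor^\Lambda_a(R_n,E)\leq\dim\Tor_a^P(\gr R_n,\gr E).$$
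For a finitely generated $P$-module $L$, let $B_q(L)$ be the total dimension of $\Tor^P_*(\gr R_n,L)$. This is the Koszul homology of $x_1^q,\ldots,x_D^q$ on $L$. We show by induction on the Krull dimension $f$ of $L$ that $B_q(L)\ll_Lq^f$.

The function $B_q$ is subadditive in short exact sequences, so we may assume that $L$ is the quotient of $P$ by a prime ideal. Let $F_*L$ be $L$ with $P$ acting through the $p$-th power map. Then $B_q(F_*L)=B_{pq}(L)$. As an $L$-module, $F_*L$ is finitely generated and torsion-free of rank $p^f$. It therefore contains a free $L$-module of rank $p^f$ with quotient of dimension less than $f$; the quotient is zero if $f=0$. Hence
$$B_{pq}(L)\leq p^fB_q(L)+O(q^{f-1}),$$
and $q^{-f}B_q(L)$ is bounded.
\end{proof}

\begin{proposition}\label{prop:modp}
We have $\beta(U_n)+2\tau(U_n)\gg p^{-c_pn}$.
\end{proposition}
\begin{proof}
Let $i$ be minimal with $j(E_i)=c_p$. The spectral sequence $\Tor_a^\Lambda(R_n,E_l)\Rightarrow H_{a+l}(\Gamma_{U_n},\F_p)$ gives
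$$\dim H_i(\Gamma_{U_n},\F_p)\geq\dim(R_n\otimes_\Lambda E_i)-\sum_{a\geq2}\dim\Tor_a^\Lambda(R_n,E_{i-a+1}).$$
By Lemma \ref{lem:tor} the first term is $\gg p^{(D-c_p)n}$ and the sum is $O(p^{(D-c_p-1)n})$. Multiply by $\mu(U_n)=p^{-D(n-1)}$ and use (\ref{eq:uct}).
\end{proof}

\section{The character of rational cohomology}\label{sec:pos}

By strong approximation, $\Gamma_H\backslash X=\G(k)\backslash(X\times\G(\mathbb A_f))/(V\times H)$. Right translations therefore make
$$\Pi:=\varinjlim_H H^*(\Gamma_H\backslash X,\C)$$
a smooth representation of the whole group $\cG(\Q_p)^d$. It is admissible, and $\Pi^H=H^*(\Gamma_H,\C)$ for every open subgroup $H\subset U_1$. The next lemma says that a negative trace on $\Pi^H$ produces torsion.

\begin{lemma}\label{lem:trace}
Let $H\subset U_1$ be an open subgroup, let $g\in U_1$ normalize $H$, and put $H'=\langle g\rangle H$. Then
$$\tr(g\,|\,\Pi^H)\geq-3\,t_p(\Gamma_{H'}).$$
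\end{lemma}
\begin{proof}
We may assume that $g\notin H$. The operator $g$ has $p$-power order on $\Pi^H$ and preserves $H^*(\Gamma_H,\Q)$. So all primitive $p^j$-th roots of unity occur as eigenvalues with a common multiplicity $a_j$. Their sum is $-1$ for $j=1$ and $0$ for $j\geq2$, whence $\tr(g\,|\,\Pi^H)=a_0-a_1$.

Put $H''=\langle g^p\rangle H$. Then $b(\Gamma_{H'})=a_0$ and $b(\Gamma_{H''})=a_0+(p-1)a_1$. The group $\Gamma_{H''}$ is normal of index $p$ in $\Gamma_{H'}$, so $\F_p[\Gamma_{H'}/\Gamma_{H''}]$ has a filtration with $p$ trivial one-dimensional quotients. By Shapiro's lemma and (\ref{eq:uct}),
$$a_0+(p-1)a_1\leq\dim H_*(\Gamma_{H''},\F_p)\leq p\dim H_*(\Gamma_{H'},\F_p)=pa_0+2p\,t_p(\Gamma_{H'}).$$
Thus $a_1-a_0\leq\frac{2p}{p-1}t_p(\Gamma_{H'})\leq3t_p(\Gamma_{H'})$.
\end{proof}

For the rest of this section and in the next one we single out one of the $d$ places above $p$, which we write first. We fix an open subgroup $W\subset K_1^{d-1}$ at the other places. Put
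\begin{equation}\label{eq:defs}
\beta_m:=\beta(K_m\times W),\qquad T_m:=\max_{K_{m+4}\subset H\subset K_m}\tau(H\times W),
\end{equation}
where $H$ runs over subgroups.

For a locally constant compactly supported function $\phi$ on $\cG(\Q_p)$, let $\Theta(\phi)$ be the trace of the finite rank operator $\int\phi(g)\mathbf 1_W(w)\,\Pi(g,w)\,d\mu(g,w)$. The distribution $\Theta$ is invariant under conjugation by $\cG(\Q_p)$, and
$$\Theta(\mathbf 1_{K_m})=\beta_m.$$

\begin{corollary}\label{cor:pos}
Let $A:=3p^{4e}$. If $\phi$ is supported on $K_m$, is constant on the cosets of $K_{m+4}$ and satisfies $0\leq\phi\leq1$, then $\Theta(\phi)\geq-AT_m$.
\end{corollary}
\begin{proof}
There are $p^{4e}$ cosets of $K_{m+4}$ in $K_m$. For $g\in K_m$, Lemma \ref{lem:trace} gives
$$\Theta(\mathbf 1_{gK_{m+4}})=\mu(K_{m+4}\times W)\,\tr\big((g,1)\,|\,\Pi^{K_{m+4}\times W}\big)\geq-3\tau(\langle g\rangle K_{m+4}\times W)\geq-3T_m.\qedhere$$
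\end{proof}

\section{Estimates at a single place}\label{sec:local}

The goal of this section is to bound the Betti numbers $\beta_n$ in terms of the torsion $T_m$.

\begin{proposition}\label{prop:local}
There is a constant $C_0>1$, depending only on $\cG$, with the following property. If $\sigma>0$ and $p^{r-\sigma}\geq C_0$, then for all $n\geq1$
$$\beta_n\ll p^{-\sigma n}\beta_1+\sum_{m\geq1}p^{-\sigma(n-m)^+}\,T_m.$$
The implied constant depends only on $\cG$, $p$ and $\sigma$. In particular it does not depend on $W$.
\end{proposition}

\subsection{Averaging over conjugates}
Let $\alpha$ be the highest root of $\cG$ and put $a:=\alpha^\vee(p)\in\cG(\Q_p)$. The cocharacter $\alpha^\vee$ defines a grading
$$\g=\g_{-2}\oplus\g_{-1}\oplus\g_0\oplus\g_1\oplus\g_2,$$
and $\Ad(a)$ acts on $\g_j$ by $p^j$. The pieces $\g_{\pm2}$ are spanned by Chevalley basis vectors $X_{\pm\alpha}$. Write $\g_{\geq i}:=\bigoplus_{j\geq i}\g_j$. Over $\C$, the orbit of $X_\alpha$ is the non-zero nilpotent orbit of smallest dimension, and this dimension is $2r$ \cite{Wa}.

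\begin{lemma}\label{lem:count}
Let $(\nu_0,\nu_1,\nu_2)=(1,r,2r-1)$. There is $C\geq1$, depending only on $\cG$, such that for all primes $p$, all non-zero $Y\in\g(\F_p)$ and $i=0,1,2$ we have
$$\big|\{u\in\cG(\F_p)\mid\Ad(u)Y\in\g_{\geq i}(\F_p)\}\big|\leq Cp^{-\nu_i}|\cG(\F_p)|.$$
\end{lemma}
\begin{proof}
First let $Y\in\g(\C)$ be non-zero, with orbit $\mathcal O$. We claim that $\mathcal O\cap\g_{\geq i}$ has codimension at least $\nu_i$ in $\mathcal O$. We may assume that the intersection is not empty.

For $i=0$, the adjoint representation is irreducible, so the irreducible variety $\mathcal O$ does not lie in a proper linear subspace.

For $i=1$, the space $\g_{\geq1}$ lies in the nilradical $\mathfrak n$ of a Borel subalgebra. So $\mathcal O$ is nilpotent and $\dim(\mathcal O\cap\mathfrak n)=\frac12\dim\mathcal O$ \cite[Theorem 3.3.7]{CG}. The codimension is at least $\frac12\dim\mathcal O\geq r$.

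For $i=2$, the orbit is that of $X_\alpha$, and the intersection has dimension $1$.

Now consider the scheme $\{(Y,u)\mid Y\neq0,\ \Ad(u)Y\in\g_{\geq i}\}$ over $\Z$ and its projection to $\g\setminus\{0\}$. By the claim, the fibers in characteristic zero have dimension at most $e-\nu_i$. The locus where this fails is constructible, so it lies over finitely many primes. These primes are absorbed by enlarging $C$. For the other primes the fibers are defined by equations of bounded number and degree, so they have $O(p^{e-\nu_i})$ rational points \cite[Lemma 1]{LW}. Finally, $|\cG(\F_p)|\gg p^e$. The constants in both estimates depend only on $\cG$.
\end{proof}

Let $du$ be the Haar probability measure on $K$. For $n\geq3$ define
$$\phi_n(x):=\int_K\mathbf 1_{K_n}(auxu^{-1}a^{-1})\,du,\qquad x\in\cG(\Q_p).$$
This is a finite convex combination of characteristic functions of conjugates of $K_n$, so
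\begin{equation}\label{eq:inv}
\Theta(\phi_n)=\beta_n.
\end{equation}
Each of these conjugates contains $K_{n+2}$ and is contained in $K_{n-2}$. Hence $\phi_n$ is supported on $K_{n-2}$, is constant on the cosets of $K_{n+2}$ and equals $1$ on $K_{n+2}$. We estimate it on the shells $S_m:=K_m\setminus K_{m+1}$.

\begin{lemma}\label{lem:shell}
We have $\phi_n\leq Cp^{-1}$ on $S_n$, $\phi_n\leq Cp^{-r}$ on $S_{n-1}$ and $\phi_n\leq Cp^{-2r}$ on $S_{n-2}$.
\end{lemma}
\begin{proof}
Let $x\in S_{n-i}$ with $i\in\{0,1,2\}$. Write $x=\exp(p^{n-i}Y)$, where $Y\in\g(\Z_p)$ is non-zero mod $p$. Then $auxu^{-1}a^{-1}\in K_n$ if and only if the graded components of $\Ad(u)Y$ satisfy
\begin{equation}\label{eq:cond}
(\Ad(u)Y)_j\in p^{i-j}\g_j(\Z_p)\qquad\textrm{for all }j.
\end{equation}
This forces $\Ad(u)Y\in\g_{\geq i}$ mod $p$. By Lemma \ref{lem:count}, the set of $u$ with the latter property has measure at most $Cp^{-\nu_i}$. This settles $i=0$ and $i=1$.

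For $i=2$ we gain one more factor of $p$. Fix $u$ such that $Y':=\Ad(u)Y\equiv\lambda X_\alpha$ mod $p$, where necessarily $\lambda\in\Z_p^\times$. Let $u_1=\exp(pZ)$ be Haar distributed in $K_1$. Then $Z$ is equidistributed mod $p$, and
$$(\Ad(u_1u)Y)_0\equiv Y'_0+p\lambda[Z_{-2},X_\alpha]\pmod{p^2}.$$
Condition (\ref{eq:cond}) for $j=0$ requires the left hand side to vanish mod $p^2$. Since $[X_{-\alpha},X_\alpha]$ is non-zero mod $p$, this happens for at most one of the $p$ values of $Z_{-2}$ mod $p$. So $\phi_n(x)\leq Cp^{-(2r-1)}p^{-1}$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:local}}
Take $C_0:=(4C)^r$. The hypothesis gives $p\geq4C$ and $p^{r-\sigma}\geq4C$. Fix $n\geq3$. By Lemma \ref{lem:shell} we have $\phi_n\leq\kappa_m$ on $S_m$ for $n-2\leq m\leq n+1$, where
$$\kappa_{n+1}=1,\qquad\kappa_n=\tfrac12,\qquad\kappa_{n-1}=\tfrac14p^{-\sigma},\qquad\kappa_{n-2}=\tfrac14p^{-2\sigma}.$$
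Put $\theta_m:=\Theta(\mathbf 1_{S_m})=\beta_m-\beta_{m+1}$. For $m$ in the above range we have $K_{m+4}\subset K_{n+2}$. So Corollary \ref{cor:pos} applies to the function $(\kappa_m-\phi_n)\mathbf 1_{S_m}$, and it gives
$$\Theta(\phi_n\mathbf 1_{S_m})\leq\kappa_m\theta_m+AT_m.$$
Summing over the four shells and using (\ref{eq:inv}), we get
$$\theta_n+\theta_{n+1}+\beta_{n+2}=\Theta(\phi_n)\leq\beta_{n+2}+\theta_{n+1}+\tfrac12\theta_n+\tfrac14p^{-\sigma}\theta_{n-1}+\tfrac14p^{-2\sigma}\theta_{n-2}+A\sum_{m=n-2}^{n+1}T_m.$$
In terms of $y_n:=p^{\sigma n}\theta_n$, this says that
$$y_n\leq\frac{y_{n-1}+y_{n-2}}2+2Ap^{\sigma n}\sum_{m=n-2}^{n+1}T_m\qquad(n\geq3).$$
For the initial terms we have $\theta_1\leq\beta_1$ and $\theta_2\leq\beta_2\leq\beta_1+AT_1$. The last inequality is Corollary \ref{cor:pos} for $\mathbf 1_{S_1}$. By induction,
$$y_n\leq A'\Big(\beta_1+\sum_{m\leq n+1}p^{\sigma m}T_m\Big)\qquad(n\geq1),$$
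where $A'$ depends only on $\cG$, $p$ and $\sigma$.

By Lemma \ref{lem:luck} we have $\beta_n=\sum_{l\geq n}\theta_l$. Therefore
$$\beta_n\leq A'\beta_1\sum_{l\geq n}p^{-\sigma l}+A'\sum_{m\geq1}T_m\sum_{l\geq\max(n,m-1)}p^{\sigma(m-l)}.$$
Summing the geometric series finishes the proof.\qed

\section{Proof of the main estimate}\label{sec:proof}

We keep the setting of Section \ref{sec:cong}, and $C_0$ is the constant of Proposition \ref{prop:local}.

\begin{theorem}\label{thm:precise}
Let $c>0$ be a real number with $c\geq c_p$ and $p^{r-c/d}>C_0$. Then there is a decreasing sequence of open subgroups $H_j\subset U_1$ such that $\bigcap_j\Gamma_{H_j}=\{1\}$ and
$$t_p(\Gamma_{H_j})\gg[\Gamma_{U_1}:\Gamma_{H_j}]^{1-c/D}.$$
\end{theorem}
\begin{proof}
Let $\mathcal H$ be the set of subgroups $H=H^{(1)}\times\dots\times H^{(d)}$ such that $K_{m_i+4}\subset H^{(i)}\subset K_{m_i}$ for some integers $m_i\geq1$. Only finitely many of them have index below any given bound. We claim that
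\begin{equation}\label{eq:claim}
\limsup_{H\in\mathcal H,\ \mu(H)\to0}\tau(H)\,\mu(H)^{-c/D}>0.
\end{equation}
Suppose not. Put $s:=c/d$ and choose $\sigma>s$ with $p^{r-\sigma}\geq C_0$. For $H$ as above we have $\mu(H)\leq\prod_ip^{-e(m_i-1)}$, and $c/D=s/e$. So there is a bounded sequence $\varepsilon_m\to0$ such that
\begin{equation}\label{eq:small}
\tau(H)\leq\varepsilon_{m_i}\,p^{-s(m_1+\dots+m_d)}\qquad\textrm{for every }i.
\end{equation}

\textbf{Step 1: one place.} Put
$$F(n_1,\ldots,n_d):=p^{s(n_1+\dots+n_d)}\beta(K_{n_1}\times\dots\times K_{n_d}).$$
Apply Proposition \ref{prop:local} at the $i$-th place with $W=\prod_{l\neq i}K_{n_l}$, and bound $T_m$ by (\ref{eq:small}). This gives
\begin{equation}\label{eq:step}
F(n_1,\ldots,n_d)\ll p^{-(\sigma-s)n_i}F(n_1,\ldots,n_{i-1},1,n_{i+1},\ldots,n_d)+\sum_{m\geq1}\varepsilon_m\,w(n_i-m),
\end{equation}
where $w(l):=p^{sl-\sigma l^+}$. The implied constant does not depend on $n_1,\ldots,n_d$. Since $0<s<\sigma$, the function $w$ is summable over $\Z$. So the last sum is bounded and tends to $0$ as $n_i\to\infty$.

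\textbf{Step 2: all places.} Applying (\ref{eq:step}) successively for $i=1,\ldots,d$ gives $F(n_1,\ldots,n_d)\ll F(1,\ldots,1)+1$. Thus $F$ is bounded. One more application of (\ref{eq:step}) then shows that $F(n,\ldots,n)\to0$, that is,
$$\beta(U_n)=o(p^{-cn}).$$
By (\ref{eq:small}) we also have $\tau(U_n)=o(p^{-cn})$. Since $c\geq c_p$, this contradicts Proposition \ref{prop:modp}. The claim (\ref{eq:claim}) follows.

\textbf{Step 3: the tower.} By (\ref{eq:claim}) there are $H_j\in\mathcal H$ with $\mu(H_j)\to0$ and $t_p(\Gamma_{H_j})\gg\mu(H_j)^{c/D-1}$. Pass to a subsequence along which, for each $i$, either the factor $H_j^{(i)}$ is constant or its level $m_i$ tends to infinity. The second case occurs for at least one $i$. A further subsequence is then decreasing. The groups $\Gamma_{H_j}$ intersect trivially because $\G(k)$ embeds in each factor $\cG(\Q_p)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
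The group $\Gamma$ contains the rational points of a compact open subgroup of $\G(\mathbb A_f)$. For all but finitely many split $p$ this subgroup has a hyperspecial direct factor at $p$. We choose the identification in Section \ref{sec:cong} so that the subgroup equals $V\times K^d$. Then $\Gamma_{U_1}\subset\Gamma$.

Take $c=N-2>0$. We have $c\geq c_p$ by Lemma \ref{lem:codim}. Since $dr>N-2$, the inequality $p^{r-c/d}>C_0$ holds for all large $p$. Theorem \ref{thm:precise} gives the required tower.
\end{proof}

\begin{remark}
The conjecture of Calegari and Emerton on completed homology \cite{CE2} predicts that $c_p\leq\delta$. If it holds, then Theorem \ref{thm:precise} gives the exponent $1-\delta/D$ whenever $\delta<dr$. This would cover $\SL(n,\Z)$ for all $n\geq3$. None of our theorems relies on this conjecture.
\end{remark}

\section{Applications}\label{sec:app}

\subsection{Groups without discrete series}
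\begin{proof}[Proof of Theorem \ref{thm:all}]
Let $\cG$ be the Chevalley group whose type is the common absolute type of the factors of $G$. Suppose that the Lie algebra of $G$ has $a$ absolutely simple factors and $b$ complex simple factors. Fix an odd prime $p>C_0^2$.

Let $d>\max(2N,a+2b)$. By weak approximation on the coefficients of a monic polynomial, there is a number field $k$ of degree $d$ with exactly $b$ complex places in which $p$ splits completely. Borel and Harder \cite[Theorem B]{BH} proved that any forms of $\cG$ prescribed at finitely many places of $k$ come from a single form over $k$. So we can choose $\G$ with the following properties:
\begin{itemize}
\item at $a$ real places it gives the absolutely simple factors of $G$, up to isogeny;
\item it is compact at the remaining real places;
\item it is split at the places above $p$.
\end{itemize}
The symmetric space of $\G$ is $X$. At least one real place is compact, so $\G$ is anisotropic and its congruence subgroups are co-compact.

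Take $c=N-2$. Then $r-c/d\geq1/2$, so $p^{r-c/d}>C_0$ and Theorem \ref{thm:precise} applies. The proof of that theorem shows that $H_j$ eventually lies in $K_m$ at some fixed place, for every $m$. Hence $\Gamma_{H_j}$ eventually lies in each term of a chain of normal subgroups of $\Gamma_{U_1}$ with trivial intersection. So the injectivity radius tends to infinity along the tower.

Going far enough up the tower, we find a lattice $\Gamma^{(d)}$ such that $\Gamma^{(d)}\backslash X$ has injectivity radius at least $d$ and
$$t_p(\Gamma^{(d)})\geq\Vol(\Gamma^{(d)}\backslash X)^{1-\frac N{de}}.$$
The numbers $N$ and $e$ depend only on $G$. Letting $d\to\infty$ proves the theorem.
\end{proof}

\subsection{Hyperbolic manifolds}
\begin{proof}[Proof of Theorem \ref{thm:hyp}]
For $N\geq5$ the field $k$ is totally real and $\G$ has type $D_{(N+1)/2}$. So $r=N-2$ and $D=dN(N+1)/2$. The condition $dr>N-2$ says that $d\geq2$, and Theorem \ref{thm:main} gives the stated exponent.

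For $N=3$ the group $\G$ is the norm one group of a quaternion algebra over the invariant trace field. So $r=1$ and $D=3d$, and Theorem \ref{thm:main} gives the exponent $1-\frac1{3d}$. This is the exponent asserted for $N=3$ in the paragraph following Theorem \ref{thm:hyp}. The displayed formula in that theorem is for $N\geq5$, where $d$ is the degree of the totally real field of definition. For $N=3$ it must be replaced by $1-\frac{1}{3d}$; in both cases the exponent is $1-(N-2)/D$. The homology of an orientable $3$-manifold has torsion only in degree $1$.
\end{proof}

\subsection{The group $\SL(3,\Z)$}
\begin{proof}[Proof of Theorem \ref{thm:sl3}]
Here $d=1$, $\delta=1$, $r=2$ and $D=8$. Take $V=\prod_{\ell\neq p}\SL(3,\Z_\ell)$. Then $\Gamma_H$ is the preimage of $H$ in $\SL(3,\Z)$, and it has cohomological dimension $3$ \cite{BS}.

By the congruence subgroup property \cite{BMS}, the profinite completion of $\Gamma_H$ is $V\times H$. The group $V$ is topologically perfect. The group $H$ is generated by at most $8$ elements, being an open subgroup of a uniform group of dimension $8$ \cite[Theorem 3.8]{DDMS}. Hence
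$$\dim H_1(\Gamma_H,\F_p)\leq8\qquad\textrm{for all }H.$$
In particular $E_0$ and $E_1$ are finite, so they have grade at least $8$.

Let $i$ satisfy $j(E_i)=c_p$. Lemma \ref{lem:codim} gives $c_p+i\leq3$. This rules out $i=0$ and $i=1$, so $c_p\leq1$. For $p>C_0$, Theorem \ref{thm:precise} with $c=1$ yields a tower with
$$t_p(\Gamma_{H_j})\gg[\SL(3,\Z):\Gamma_{H_j}]^{7/8}.$$
The group $H_1$ contributes at most $8$ to $t_p$. The group $H_3(\Gamma_{H_j},\Z)$ is torsion-free because $3$ is the cohomological dimension, and the higher groups vanish. So all but a bounded part of $t_p$ comes from $H_2$.
\end{proof}

\end{document}
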